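\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pd}[2]{\frac{\partial #1}{\partial #2}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\gh}{\hat{g}}

\title[Instability of negative Einstein metrics]{On the instability of negative Einstein metrics \\ under the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
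\begin{abstract}
In every dimension $n\geq 4$, we construct an eternal solution to the normalized Ricci flow on a closed manifold which runs from one Einstein metric of negative scalar curvature to another. In particular, a closed negative Einstein manifold need not be stable, and we show that its index can be any nonnegative integer.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a closed manifold of dimension $n$. The subject of this paper is the expanding normalization
\begin{equation}\label{eq:nrf}
\pd{g}{t} = -2\left(\Rc(g) + (n-1)g\right)
\end{equation}
of the Ricci flow on $X$. Its fixed points are the metrics with $\Rc(g) = -(n-1)g$, which we will call \emph{negative Einstein metrics}. In DeTurck's gauge, the linearization of \eqref{eq:nrf} at a fixed point is $\partial_t h = -Lh$, where
\[
Lh = -\Delta h - 2\Rm(h)
\]
is the Einstein operator on symmetric two-tensors. The \emph{index} of the fixed point is the number of negative eigenvalues of $L$. The fixed point is \emph{stable} if its index is zero and \emph{nondegenerate} if $L$ has no kernel.

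The local theory of \eqref{eq:nrf} is well developed. Kr\"oncke \cite{Kroencke} proved that a local maximum of the expander entropy of \cite{FIN} is dynamically stable, and that any other fixed point is the backward limit of a nontrivial ancient solution. Kotschwar \cite{Kotschwar} proved that a nonstationary solution can approach a fixed point, stable or not, at most exponentially fast. However, no example of the unstable alternative seems to have been known. Negative Einstein metrics are stable if they are negatively curved, locally symmetric, or K\"ahler \cite{Besse, DWW, Koiso}, and it is a long-standing question whether every closed Einstein manifold of nonpositive scalar curvature is stable (see \cite{Dai, SchwahnSemmelmann}). We answer this question in the negative, and follow an unstable trajectory to its limit.

\begin{theorem}\label{thm:main}
For every $n\geq 4$, there is a closed, connected, orientable $n$-manifold $X$ with a smooth solution $g(t)$ to \eqref{eq:nrf} on $X\times(-\infty,\infty)$ which converges smoothly and exponentially fast to metrics $g_{\pm}$ as $t\to\pm\infty$. The limits are nondegenerate negative Einstein metrics. The metric $g_-$ has index one, the metric $g_+$ is stable, and $\Vol(g_+) < \Vol(g_-)$.
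\end{theorem}

In terms of the unnormalized equation,
\[
\tilde g(\tau) = 2(n-1)\tau\, g\left(\frac{\log \tau}{2(n-1)}\right), \quad \tau\in(0,\infty),
\]
is a Ricci flow on a closed manifold which emerges from one self-similar expanding solution and is asymptotic to a different one. The construction can be repeated at several places in the same manifold.

\begin{theorem}\label{thm:index}
For every $n\geq 4$ and $k\geq 1$, there is a closed, connected, orientable $n$-manifold which carries nondegenerate negative Einstein metrics $g_0, g_1, \ldots, g_k$ such that $g_j$ has index $j$ and
\[
\Vol(g_0) < \Vol(g_1) < \cdots < \Vol(g_k).
\]
\end{theorem}

The dimension restriction is necessary, since a negative Einstein metric in dimension two or three is hyperbolic. In dimension four, we do not know of an earlier example of a closed manifold with two negative Einstein metrics of different volumes. The Yamabe constant of such a metric is $-n(n-1)\Vol^{2/n}$, so $g_-$ is a negative Einstein metric which fails to attain the Yamabe invariant of its manifold (cf.\ \cite{LeBrun}). Theorem \ref{thm:main} also shows that the a priori entropy bound in Proposition 5.2 of \cite{Kotschwar} cannot be dropped in the expanding case.

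For shrinking solitons, instability is common, and the ancient solutions issuing from a compact shrinker have been studied in detail by Li \cite{Li}. On the expanding side, Naff-Ozuch \cite{NaffOzuch} have recently proved the stability of all four-dimensional K\"ahler expanding solitons. Our method gives no information about Ricci-flat metrics, since it depends on the spectral gap of $L$ on hyperbolic manifolds.

The manifolds are obtained from hyperbolic manifolds by surgery on a closed geodesic. If the geodesic has length $\beta$ and trivial holonomy, then a wide tube around it closely matches the end of a Riemannian anti-de Sitter Schwarzschild metric on $\RR^2\times S^{n-2}$. As Hawking-Page \cite{HawkingPage} observed, there are two such metrics for each $\beta$ below a critical value $\beta_*$, the small and the large black hole, and they merge at $\beta_*$. We choose $\beta$ slightly less than $\beta_*$ and glue in each of them. Both perturb to Einstein metrics, and the flow near these two metrics is essentially one-dimensional.

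Noncompact Einstein models have been glued into hyperbolic manifolds by Anderson \cite{Anderson}, Bamler \cite{Bamler}, Fine-Premoselli \cite{FinePremoselli}, and Hamenst\"adt-J\"ackel \cite{HamenstaedtJaeckel}. From the last of these papers we take the idea of widening the tube in finite covers while its core stays fixed, which makes the gluing error small in $L^2$. The geodesics are produced by the doubling construction of Agol \cite{Agol} and Belolipetsky-Thomson \cite{BelolipetskyThomson}.

The behavior of the models is familiar in the physics literature. The negative mode of the Schwarzschild metric was found by Gross-Perry-Yaffe \cite{GPY}. Prestidge \cite{Prestidge} computed that its anti-de Sitter counterpart disappears at $\beta_*$, and Headrick-Wiseman \cite{HeadrickWiseman} simulated a Ricci flow from a small to a large black hole in a cavity. Chru\'sciel-Delay-Klinger \cite{CDK} have proved nondegeneracy results for these metrics. We need to know the bottom of the spectrum at $\beta_*$ itself, in all dimensions, and we determine it directly in Section \ref{sec:spectrum}. The main observation there is that two components of a rotationally invariant eigentensor satisfy a closed system to which the maximum principle applies.

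\section{The Einstein operator and the gauged flow}\label{sec:operator}
We write $\Rm(h)_{ij} = R_{iklj}h_{kl}$, so that $\Rm(g) = \Rc(g)$, and use $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ pairing and norm. For any metric, let
\[
Q(h) = \int \left(|\nabla h|^2 - 2\langle \Rm(h), h\rangle\right)dV
\]
be the quadratic form of $L$. For compactly supported $h$, Koiso's Bochner formula \cite{Koiso} reads
\[
Q(h) = \int\left(\tfrac12|\nabla_ih_{jk} - \nabla_jh_{ik}|^2 + |\dv h|^2 - R_{ij}h_{ik}h_{jk} - \langle \Rm(h), h\rangle\right)dV.
\]
Thus, if the curvature tensor differs by at most $\varepsilon(x)$ from that of constant curvature $-1$, then
\begin{equation}\label{eq:koiso}
Q(h)\geq \int (n-2 - C\varepsilon)|h|^2\,dV.
\end{equation}

Put $E(g) = \Rc(g) + (n-1)g$. At a negative Einstein metric, we have the standard identities
\[
\tr Lh = (-\Delta + 2(n-1))\tr h, \quad \dv Lh = (-\Delta + n-1)\dv h
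\]
(see \cite{Besse}). If the metric is complete with bounded curvature, it follows that an $L^2$-eigentensor of $L$ with eigenvalue less than $n-1$ is trace-free and divergence-free. The linearization of $E$ in a trace-free direction $h$ is given by
\begin{equation}\label{eq:lin}
2\,\delta E(h) = Lh + \Lc_{\dv h}\,g.
\end{equation}

Given an arbitrary background metric $\bar g$, write $g = \bar g + h$ and define
\[
W^k = g^{ij}(\Gamma_{ij}^k - \bar\Gamma_{ij}^k), \quad \Phi(h) = -2E(g) + \Lc_Wg.
\]
The field $W$ vanishes precisely when the identity map from $g$ to $\bar g$ is harmonic. A solution to the \emph{gauged flow}
\begin{equation}\label{eq:gauged}
\partial_t h = \Phi(h)
\end{equation}
becomes a solution to \eqref{eq:nrf} after pull-back by the flow of $-W$. In terms of the operators of $\bar g$,
\begin{equation}\label{eq:expansion}
\Phi(h) = -2E(\bar g) - Lh - E(\bar g)h - hE(\bar g) + N(h),
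\end{equation}
where $N(h)$ is the sum of $(g^{ij} - \bar g^{ij})\nabla_i\nabla_j h$ and terms of the form $\nabla h*\nabla h$, $\Rm * h*h$ with coefficients depending smoothly on $h$. If $\Phi(h) = 0$, the contracted Bianchi identity gives $\Delta_g W + \Rc(g)(W) = 0$. On a closed manifold, a zero of $\Phi$ with $\Rc(g) < 0$ therefore has $W=0$ and is a negative Einstein metric.

Fix an integer $\ell > n/2 + 2$. Our background metrics will have large volume but \emph{bounded geometry}, that is, a lower bound on the injectivity radius and bounds on the curvature and its derivatives. The constants in the embedding $H^{\ell}\subset C^2$, in the product estimates on $H^{\ell-2}$, and in the elliptic estimate
\begin{equation}\label{eq:elliptic}
\|h\|_{H^{\ell}} \leq C\left(\|Lh\|_{H^{\ell-2}} + \|h\|\right)
\end{equation}
depend only on these bounds, as one sees by summing local estimates. In particular, $N$ is a smooth map from a ball of uniform radius in $H^{\ell}$ to $H^{\ell-2}$. It has uniformly bounded derivatives of each order and satisfies $N(0) = 0$ and $DN(0) = 0$.

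\section{Some preliminaries on the model spaces}\label{sec:models}
From now on, $n\geq 4$.

\subsection{The black hole metrics}
For each $m\geq 0$, the metric
\begin{equation}\label{eq:ansatz}
V^{-1}dr^2 + V\,d\theta^2 + r^2g_{S^{n-2}}, \quad V = r^2 + 1 - mr^{3-n},
\end{equation}
satisfies $E=0$ where $V>0$. Given $b>0$, take
\[
m = b^{n-1} + b^{n-3}, \quad \beta(b) = \frac{4\pi}{V'(b)} = \frac{4\pi b}{(n-1)b^2 + n-3}.
\]
With $r\geq b$ and $\theta\in\RR/\beta(b)\ZZ$, the expression \eqref{eq:ansatz} defines a complete smooth metric $G_b$ on $\RR^2\times S^{n-2}$. Here $\sqrt{r-b}\,e^{2\pi i\theta/\beta}$ is a smooth coordinate on the first factor. The function $\beta(b)$ attains its maximum
\[
\beta_* = \frac{2\pi}{\sqrt{(n-1)(n-3)}} \quad\text{at}\quad b_* = \sqrt{\frac{n-1-2}{n-1}} = \sqrt{\frac{n-3}{n-1}}.
\]
Each $\beta<\beta_*$ is attained at exactly two points $b_{\pm} = b_*e^{\pm s}$, where $s>0$.

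We will use the orthonormal frame consisting of $e_1 = \sqrt V\partial_r$, $e_2 = V^{-1/2}\partial_\theta$, and vectors $e_a$, $3\leq a\leq n$, tangent to the spheres. Put
\[
w = mr^{1-n}, \quad A = \frac{\sqrt V}{r}, \quad B = \frac{V'}{2\sqrt V},
\]
so that $A^2 = 1 + r^{-2} - w$ and $AB = 1 + \frac{n-3}{2}w$. The fields $e_1$ and $e_2$ are parallel along $e_1$, and
\begin{equation}\label{eq:connection}
\nabla_2e_1 = Be_2, \quad \nabla_2e_2 = -Be_1, \quad \nabla_ae_1 = Ae_a, \quad \nabla_ae_2 = 0.
\end{equation}
The curvature operator is diagonal in this frame, with sectional curvatures
\[
K_{12} = -1 + \tfrac{(n-2)(n-3)}{2}w, \quad K_{1a} = K_{2a} = -AB, \quad K_{aa'} = -1 + w.
\]
The tensor
\[
P = e^1\otimes e^1 + e^2\otimes e^2 - \tfrac{2}{n-2}\textstyle\sum_a e^a\otimes e^a
\]
is smooth, trace-free, and parallel along $e_1$ and $e_2$. It is an eigentensor of $\Rm$ with eigenvalue $1 + \frac{n(n-3)}{2}w$. The other eigenvalues of $\Rm$ on trace-free tensors are $-K_{12}$, $-K_{1a}$, and $-K_{aa'}$, and these are at most $1 + \frac{n-3}{2}w$. We will also need the identity
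\begin{equation}\label{eq:hardyweight}
H_a := -r^{a}\Delta r^{-a} = a(n-1-a) + a(n-3-a)r^{-2} + a^2w, \quad a\in\RR.
\end{equation}

\subsection{Tubes in closed hyperbolic manifolds}
When $m=0$, the metric \eqref{eq:ansatz} is hyperbolic. Let $T(\beta,\rho)$ denote the region $0\leq r\leq \rho$, $\theta\in\RR/\beta\ZZ$, with this metric. It is the tube of radius $\sinh^{-1}\rho$ about a closed geodesic of length $\beta$ with trivial holonomy. The proof of the next lemma is based on the constructions in \cite{Agol, BelolipetskyThomson}.

\begin{lemma}\label{lem:tubes}
There is a dense set of $\beta\in(0,\infty)$ with the following property. For all $k$ and $\rho$, some closed, connected, orientable hyperbolic $n$-manifold of injectivity radius at least $\min\{1,\beta/2\}$ contains $k$ disjoint isometric copies of $T(\beta,\rho)$.
\end{lemma}

\begin{proof}
Let $\Oc = \ZZ[\sqrt2]$, and realize $\HH^n$ using the form
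\[
\langle x,x\rangle = -\sqrt2x_0^2 + x_1^2 + \cdots + x_n^2.
\]
The Galois conjugate of this form is positive definite, and the group $\Gamma$ of orientation-preserving isometries of $\HH^n$ with entries in $\Oc$ is a cocompact lattice \cite{BorelHC}. Let $\Gamma_\nu$ be its congruence subgroup of level $\nu\in\mathbb{N}$. Only finitely many conjugacy classes in $\Gamma$ move some point by at most $2$. Hence, for large $\nu$, the quotient $\HH^n/\Gamma_\nu$ is a closed manifold of injectivity radius at least $1$.

The directions of the vectors in $\Oc^{n+1}$ are dense. Given an open interval $I\subset(0,\infty)$, we may therefore choose spacelike $v_1, v_2, v_3\in\Oc^{n+1}$ whose orthogonal hyperplanes $\Pi_i$ are disjoint, bound a common region, and satisfy
\[
\beta := 2d(\Pi_1,\Pi_2)\in I, \quad d(\Pi_3, \Pi_1\cup\Pi_2) > \beta/2.
\]
For $\gamma\in\Gamma_\nu$, the number $x = \langle\gamma v_i,v_j\rangle - \langle v_i,v_j\rangle$ belongs to $\nu\Oc$, and its conjugate $x'$ is bounded independently of $\gamma$ and $\nu$. Since $xx'\in \nu^2\ZZ$, either $x = 0$ or $|x|\geq \nu^2/C$. In the second case, $d(\gamma\Pi_i,\Pi_j)$ is as large as we please when $\nu$ is large. In the first case, $d(\gamma\Pi_i,\Pi_j) = d(\Pi_i,\Pi_j)$ if $i\neq j$, while $\gamma v_i = v_i$ if $i=j$, by the equality case of the Cauchy-Schwarz inequality for the conjugate form.

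Fix a ball which meets $\Pi_3$ and contains the common perpendicular of $\Pi_1$ and $\Pi_2$. For large $\nu$, the $\Pi_i$ project to three disjoint, embedded, two-sided, closed hypersurfaces in $\HH^n/\Gamma_\nu$. Any two lifts of these hypersurfaces are at distance at least $\beta/2$, and the $\Pi_i$ are the only lifts which meet the ball. Cut along the hypersurfaces, and let $M_0$ be the double of the piece which contains the common perpendicular. This piece has boundary components $\Sigma_1$, $\Sigma_2$, $\Sigma_3$ corresponding to the $\Pi_i$.

The manifold $M_0$ is closed, orientable, and hyperbolic. Each of its closed geodesics either lies in one copy of the piece or contains two arcs joining distinct lifts, so its injectivity radius is at least $\min\{1,\beta/2\}$. The common perpendicular doubles to a closed geodesic of length $\beta$. This geodesic is represented by the product $\gamma$ of the reflections in $\Pi_1$ and $\Pi_2$, so it has trivial holonomy. It crosses $\Sigma_1$ exactly once, so $\gamma$ is primitive. It misses the nonseparating hypersurface $\Sigma_3$, so intersection with $\Sigma_3$ defines a surjection $\pi_1(M_0)\to\ZZ$ which vanishes on $\gamma$.

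The group $\langle\gamma\rangle$ is both the centralizer of $\gamma$ in $\pi_1(M_0)$ and the stabilizer of its axis. Only finitely many nontrivial double cosets of $\langle\gamma\rangle$ carry the axis to within distance $2\sinh^{-1}\rho$ of itself. Since $\pi_1(M_0)$ is residually finite, it has a finite quotient in which none of their representatives commutes with $\gamma$. The preimage of the centralizer of the image of $\gamma$ contains $\gamma$ and misses these double cosets. It thus defines a finite cover in which $T(\beta,\rho)$ embeds. The homomorphism to $\ZZ$ remains nontrivial on this cover, and the associated $k$-fold cyclic cover contains $k$ disjoint lifts of the tube.
\end{proof}

\section{Locating the bottom of the spectrum}\label{sec:spectrum}
In this section we prove the following statement about the models.

\begin{proposition}\label{prop:spectrum}
There is $c_0\in(0,1]$ such that, for $b$ sufficiently close to $b_*$, the $L^2$-spectrum of $L$ on $G_b$ consists of a simple eigenvalue $\lambda(b)$ and a subset of $[c_0,\infty)$. Moreover, $\lambda(b_*) = 0$ and $\lambda'(b_*) > 0$.
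\end{proposition}

Since $w\to0$ at infinity, \eqref{eq:koiso} shows that the spectrum below $n-2$ consists of isolated eigenvalues of finite multiplicity. When $b = b_*$, we will use the variable $y = b_*/r\in(0,1]$, in terms of which
\begin{equation}\label{eq:y}
r^{-2} = \tfrac{n-1}{n-3}\,y^2, \quad w = \tfrac{2(n-2)}{n-3}\,y^{n-1}.
\end{equation}

\subsection{An explicit solution to the linearized equation}
Let $\partial_mG$ denote the derivative of \eqref{eq:ansatz} with respect to $m$ at fixed $r$ and $\theta$. On the region $r>b$, define
\[
J_b = -\frac{1}{2(n-2)}\left(\Lc_{r^{2-n}\partial_r}G_b + \frac{V'(b)}{b}\,\partial_mG\right).
\]
This tensor is diagonal in our frame, with entries $p_b$, $q_b$, and $-r^{1-n}/(n-2)$, where
\[
q_b = \frac{(n-3)(w(b)-w)}{2(n-2)A^2}\,r^{1-n}, \quad p_b = r^{1-n} - q_b.
\]
It is trace-free and solves $\delta E(J_b) = 0$. Its derivatives are $O(r^{1-n})$ at infinity, and hence square-integrable there. The functions $p_b$ and $q_b$ extend smoothly in $r$ to $r=b$, and
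\begin{equation}\label{eq:mismatch}
(p_b - q_b)(b) = \frac{(n-1)b^2 - (n-3)}{(n-2)\left((n-1)b^2 + n-3\right)}\,b^{1-n}.
\end{equation}
From \eqref{eq:connection} we also have
\begin{equation}\label{eq:divJ}
\dv J_b = \big(e_1p_b + B(p_b - q_b) + A((n-1)p_b + q_b)\big)e^1.
\end{equation}

Write $J_*$, $p_*$, $q_*$ for these objects when $b = b_*$. By \eqref{eq:y},
\[
p_* = \frac{n-1}{n-3}\cdot\frac{y^2 - y^{n-1}}{A^2}\,r^{1-n}, \quad q_* = \frac{1 - y^{n-1}}{A^2}\,r^{1-n}.
\]
Both functions are positive on $[b_*,\infty)$, and they agree at $b_*$. As
\[
V(e^1\otimes e^1 - e^2\otimes e^2) = 2dr^2 - V(e^1\otimes e^1 + e^2\otimes e^2)
\]
is smooth, $J_*$ extends smoothly across $r = b_*$. The trace of \eqref{eq:lin} gives $\dv\dv J_* = 0$. The radial field $\dv J_*$ therefore has constant flux through the level sets of $r$, and the flux is zero by smoothness. Thus $\dv J_* = 0$ and $LJ_* = 0$.

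\subsection{The kernel at the critical radius}
Throughout this subsection, $b = b_*$. We decompose a trace-free tensor as $h = uP + h'$, where $h'$ is pointwise orthogonal to $P$.

\begin{lemma}\label{lem:hardy}
Suppose that $h\in H^1$ is trace-free and nonzero, and that $u$ has mean zero on every orbit of $\partial_\theta$. Then $Q(h)>0$.
\end{lemma}

\begin{proof}
For any tensor $U\in H^1$, expanding $\|\nabla_1U + aAU\|^2\geq0$ and integrating by parts gives
\[
\|\nabla_1U\|^2\geq \int H_a|U|^2\,dV.
\]
We apply this to $uP$ with $a = n-2$ and to $h'$ with $a = (n-1)/2$. Wirtinger's inequality on the orbits of $\partial_\theta$ gives in addition
\[
\|\nabla_2h\|^2 \geq \int \frac{(2\pi/\beta_*)^2}{V}|uP|^2\,dV = \int\frac{(n-1)(n-3)}{r^2A^2}|uP|^2\,dV.
\]
Discarding the spherical derivatives, and using \eqref{eq:hardyweight} and the eigenvalues of $\Rm$, we obtain
\[
Q(h)\geq\int \left(\omega_1|uP|^2 + \omega_2|h'|^2\right)dV,
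\]
where
\begin{align*}
\omega_1 &= (n-4)A^2 + \frac{n-3}{r^2}\left(\frac{n-1}{A^2} - 2\right),\\
\omega_2 &= \frac{(n-1)^2 - 8}{4} + \frac{(n-1)(n-5)}{4r^2} + \frac{(n-1)^2 - 4(n-3)}{4}\,w.
\end{align*}
By \eqref{eq:y}, the maximum of $A^2$ occurs where $y^{n-3} = 1/(n-2)$, and there $A^2 = 1+y^2$. This maximum is $5/4$ when $n=4$, and is always less than $2$. So $A^2 < (n-1)/2$ and $\omega_1>0$. Clearly $\omega_2>0$ when $n\geq5$. When $n = 4$, we have $\omega_2 = \frac14 - \frac94y^2 + 5y^3$, whose minimum on $[0,1]$ is attained at $y = 3/10$ and is positive.
\end{proof}

Next we treat the tensors which are invariant under $\partial_\theta$. Put $D = (n-1)(n-3)w$ and define $\Pc = (\Pc_1,\Pc_2)$ by
\begin{align*}
\Pc_1(p,q) &= \Delta p + 4A\,e_1p + \left(6AB - 2B^2 + 2(n-1)A^2\right)p + \left(2(A-B)^2 + D\right)q,\\
\Pc_2(p,q) &= \Delta q + \left(2AB - 2B^2\right)q + \left(2B^2 + D\right)p.
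\end{align*}
Note that the coefficient of $q$ in $\Pc_1$ and that of $p$ in $\Pc_2$ are positive.

\begin{lemma}\label{lem:system}
Suppose that $h$ is trace-free, divergence-free, and invariant under $\partial_\theta$. Let $p = h_{11}$ and $q = h_{22}$. Then $((Lh)_{11}, (Lh)_{22}) = -\Pc(p,q)$ on the region $r>b_*$.
\end{lemma}

\begin{proof}
For a vector field $e$,
\[
(\Delta h)(e,e) = \Delta(h(e,e)) - 4(\nabla_jh)(\nabla_je,e) - 2h(\Delta e,e) - 2h(\nabla_je,\nabla_je).
\]
By \eqref{eq:connection}, $\Delta e_1 = -(B^2 + (n-2)A^2)e_1$ and $\Delta e_2 = -B^2e_2$. The three hypotheses on $h$ give
\[
\textstyle\sum_ah_{aa} = -(p+q), \quad \nabla_2h_{21} = B(p-q), \quad \sum_a\nabla_ah_{a1} = -e_1p - B(p-q).
\]
Substituting, we find that
\begin{align*}
(\Delta h)_{11} &= \Delta p + 4A\,e_1p + (4AB - 2B^2)(p-q) + 2A^2((n-1)p + q),\\
(\Delta h)_{22} &= \Delta q + 2B^2(p-q).
\end{align*}
Finally, $2(K_{12} + AB) = D$, so $2\Rm(h)_{11} = 2ABp + Dq$ and $2\Rm(h)_{22} = 2ABq + Dp$.
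\end{proof}

In particular, $(p_*,q_*)$ is a positive solution to $\Pc = 0$, which we may use as a barrier.

\begin{lemma}\label{lem:comparison}
Let $p$ and $q$ be smooth functions of $r\in[b_*,\infty)$ with $p(b_*) = q(b_*)$ and $p, q = o(r^{-5/2})$. Suppose that $\Pc(p,q) = \Lambda\cdot(p,q)$ for a bounded smooth function $\Lambda(r)\geq0$. Then $(p,q)$ is a multiple of $(p_*,q_*)$, and it vanishes unless $\Lambda\equiv0$.
\end{lemma}

\begin{proof}
We read inequalities between pairs componentwise. Let $S = r^{-5/2}(1,2)$. As $r\to\infty$, we have $A, B\to1$ and $D\to0$, so
\[
r^{5/2}\,\Pc S\longrightarrow\left(\tfrac{3-2n}{4},\ \tfrac{39 - 10n}{2}\right).
\]
Thus $(\Pc - \Lambda)S<0$ on some interval $[r_1,\infty)$ with $r_1>b_*$.

Suppose $(p,q)$ is nontrivial. By uniqueness for ordinary differential equations, it is nontrivial on $[b_*,r_1]$. After a change of sign, there is then $t>0$ such that
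\[
U = (U_1,U_2) = t(p_*,q_*) - (p,q)
\]
is nonnegative on $[b_*,r_1]$, and one of its components vanishes at some $r_0\in[b_*,r_1]$. We have
\begin{equation}\label{eq:super}
(\Pc - \Lambda)U = -t\Lambda\cdot(p_*,q_*)\leq0.
\end{equation}

We claim that $U\geq0$ on $[r_1,\infty)$ as well. If not, then, since $U = o(r^{-5/2})$, there is a least $\varepsilon>0$ for which $U+\varepsilon S\geq0$ on this interval, and some component of $U+\varepsilon S$ has an interior zero. The corresponding component of $(\Pc-\Lambda)(U+\varepsilon S)$ is nonnegative at that point, a contradiction.

If $r_0>b_*$, the strong maximum principle shows that one component of $U$ vanishes identically. By \eqref{eq:super} and the positivity of the coupling coefficients, so does the other, and $\Lambda\equiv0$.

If $r_0 = b_*$, then both components vanish at $r_0$. Let $Z = U_1+U_2$ and add the two inequalities in \eqref{eq:super}. The singular terms $B^2$ cancel, leaving
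\[
r^{2-n}(r^{n-2}VZ')' + 4r^{-1}V\,U_1'\leq CZ
\]
near $b_*$. Multiplying by $r^{n-2}$ and integrating from $b_*$, we obtain
\[
r^{n-2}VZ' + 4r^{n-3}VU_1\leq C\int_{b_*}^rZ.
\]
Since $V$ has a simple zero at $b_*$, this implies $Z'(r)\leq C\max_{[b_*,r]}Z$. Hence $Z$ vanishes near $b_*$, and we are back in the previous case.
\end{proof}

\begin{lemma}\label{lem:kernel}
On $G_{b_*}$, the operator $L$ is nonnegative and its $L^2$-kernel is spanned by $J_*$.
\end{lemma}

\begin{proof}
Suppose that $h\in L^2$ and $Lh = \lambda h$ with $\lambda\leq0$. Then $h$ is trace-free and divergence-free. The difference between $h$ and its average over the flow of $\partial_\theta$ solves the same equation, so it vanishes by Lemma \ref{lem:hardy}. Thus $h$ is invariant under $\partial_\theta$. The components $h_{11}$ and $h_{22}$ are then smooth functions on $[b_*,\infty)\times S^{n-2}$ which agree when $r = b_*$.

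To estimate their decay, let $\chi = \min\{r,\rho\}$. By \eqref{eq:koiso},
\[
\int(n-2-Cw)\chi^2|h|^2\,dV\leq Q(\chi h) = \int\left(\lambda\chi^2 + |\nabla\chi|^2\right)|h|^2\,dV\leq\int A^2\chi^2|h|^2\,dV.
\]
Since $A^2\to1<n-2$ at infinity, $\|\chi h\|$ and $Q(\chi h)$ are bounded independently of $\rho$. Hence $rh\in H^1$.

Let $p(r)$ and $q(r)$ be the integrals over $S^{n-2}$ of $h_{11}$ and $h_{22}$ against a spherical harmonic with eigenvalue $\mu\geq0$. Near infinity, $r^{(n+1)/2}p$ and $r^{(n+1)/2}q$ are $H^1$ functions of $\log r$. So $p,q = o(r^{-(n+1)/2})$, and in particular $p, q = o(r^{-5/2})$. By Lemma \ref{lem:system}, they satisfy the hypotheses of Lemma \ref{lem:comparison} with $\Lambda = \mu r^{-2} - \lambda$.

It follows that $(h_{11},h_{22}) = t(p_*,q_*)$ for a constant $t$, which is zero unless $\lambda = 0$. The tensor $h - tJ_*$ satisfies $L(h-tJ_*) = \lambda(h - tJ_*)$ and is pointwise orthogonal to $P$. It vanishes by Lemma \ref{lem:hardy}.
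\end{proof}

\subsection{The crossing of the lowest eigenvalue}
\begin{proof}[Proof of Proposition \ref{prop:spectrum}]
Identify the underlying manifolds of the $G_b$ by means of the coordinates $r/b$ and $\theta/\beta(b)$. As $b\to b_*$, the metrics $G_b$ and their derivatives converge uniformly, as measured by $G_{b_*}$. The first assertion then follows from Lemma \ref{lem:kernel} and the min-max principle. We may choose eigentensors $\xi_b$ for $\lambda(b)$ which converge to $J_*$ in $L^2$ and locally smoothly. They are trace-free and divergence-free.

By \eqref{eq:lin}, $LJ_b = -\Lc_{\dv J_b}G_b$ on $\{r>b\}$. We pair this equation with $\xi_b$ and integrate by parts over $\{r\geq b+\varepsilon\}$. The boundary terms on the left tend to zero with $\varepsilon$, since $J_b$ and $\nabla_1J_b$ are bounded. On the right, only the boundary term
\[
2\int_{\{r = b+\varepsilon\}}(\dv J_b)(e_1)\,\xi_b(e_1,e_1)
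\]
remains. The circles in this hypersurface have length $\beta\sqrt V$, and $\beta\sqrt VB\to2\pi$ as $\varepsilon\to0$. So \eqref{eq:divJ} yields
\[
\lambda(b)\,(J_b,\xi_b) = 2\pi\,(p_b - q_b)(b)\int_{\{r=b\}}\left((\xi_b)_{11} + (\xi_b)_{22}\right).
\]
As $b\to b_*$, the inner product tends to $\|J_*\|^2$, and the integrand tends to $b_*^{1-n}>0$. The proposition now follows from \eqref{eq:mismatch}.
\end{proof}

\section{Passing to closed manifolds}\label{sec:gluing}
Fix $k\geq1$ and a length $\beta<\beta_*$ from the dense set in Lemma \ref{lem:tubes}. We take $\beta$ so close to $\beta_*$ that Proposition \ref{prop:spectrum} applies to $b_{\pm} = b_*e^{\pm s}$, with
\begin{equation}\label{eq:lambdasize}
cs\leq\pm\lambda(b_\pm)\leq Cs < c_0/4.
\end{equation}

For large $\rho$, let $M = M_\rho$ be a manifold from Lemma \ref{lem:tubes} which contains $k$ disjoint copies of $T(\beta,3\rho)$. Choose $b_1,\ldots,b_k\in\{b_-,b_+\}$, and let $m_i$ be the corresponding values of $m$. Fix a smooth cutoff function $\chi$ which equals one on $(-\infty,1]$ and zero on $[2,\infty)$. We replace the $i$th tube by the region $b_i\leq r\leq3\rho$ in $\RR^2\times S^{n-2}$, equipped with the metric \eqref{eq:ansatz} for
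\[
V = r^2 + 1 - \chi(r/\rho)\,m_i\,r^{3-n}.
\]
The result is a closed, connected, orientable Riemannian manifold $(X,\gh)$. The smooth manifold $X$ is obtained from $M$ by $k$ surgeries and does not depend on the choice of the $b_i$. The metric $\gh$ has bounded geometry, with bounds depending only on $n$.

\begin{proposition}\label{prop:gluing}
For all sufficiently large $\rho$, there is a negative Einstein metric $g$ on $X$ with the following properties as $\rho\to\infty$.
\begin{enumerate}
\item[(a)] For each $j$, $\|g - \gh\|_{H^j}\to0$.
\item[(b)] The Einstein operator of $g$ has exactly $k$ eigenvalues less than $c_0/2$, and they converge to $\lambda(b_1),\ldots,\lambda(b_k)$.
\item[(c)] The volume of $g$ satisfies
\[
\Vol(g) = \Vol(M) + \frac{\beta\,|S^{n-2}|}{2(n-1)}\sum_{i=1}^k\left(b_i^{n-3} - b_i^{n-1}\right) + o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The tensor $E(\gh)$ is supported in the regions $\rho\leq r\leq2\rho$. These have volume $O(\rho^{n-1})$, and on them $E(\gh)$ and its derivatives are $O(\rho^{1-n})$. Thus
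\begin{equation}\label{eq:error}
\|E(\gh)\|_{H^j} = O(\rho^{(1-n)/2})
\end{equation}
for each $j$.

We first prove (b) for the operator $L$ of $\gh$. Choose smooth functions with $\eta_0^2 + \cdots + \eta_k^2 = 1$ whose first two derivatives are $O(1/\log\rho)$ and such that, for $i\geq1$, $\eta_i$ is supported in the region $r<\rho$ of the $i$th inserted piece and equals one where $r\leq\sqrt\rho$. Then
\[
Q(h) = \sum_{i=0}^k\left(Q(\eta_ih) - \int|\nabla\eta_i|^2|h|^2\,dV\right).
\]
By \eqref{eq:koiso}, $Q(\eta_0h)\geq(n-2-o(1))\|\eta_0h\|^2$. For $i\geq 1$, the metric $\gh$ coincides with $G_{b_i}$ on the support of $\eta_i$. If $h$ is orthogonal to the $k$ tensors $\eta_i\xi_{b_i}$, Proposition \ref{prop:spectrum} gives $Q(\eta_ih)\geq c_0\|\eta_ih\|^2$, and so $Q(h)\geq(c_0-o(1))\|h\|^2$. On the other hand, these $k$ tensors have disjoint supports, their norms have positive limits, and
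\[
\|(L-\lambda(b_i))(\eta_i\xi_{b_i})\|\to0.
\]
This proves (b) for $\gh$.

By \eqref{eq:elliptic} and \eqref{eq:lambdasize}, the inverse $L^{-1}:H^{\ell-2}\to H^\ell$ is bounded independently of $\rho$. Take $\bar g = \gh$ in \eqref{eq:expansion}. In view of \eqref{eq:error}, the map $h\mapsto h + L^{-1}\Phi(h)$ is a contraction of a fixed small ball in $H^\ell$ when $\rho$ is large, and its fixed point satisfies $\|h\|_{H^\ell} = O(\rho^{(1-n)/2})$. The same argument applies with any larger $\ell$ and produces the same fixed point. The metric $g = \gh+h$ is smooth by elliptic regularity and has negative Ricci curvature. It is therefore a negative Einstein metric, and (a) holds. Since $h\to0$ in $C^2$, assertion (b) passes from $\gh$ to $g$ by the min-max principle.

For (c), consider the functional
\[
\mathcal S(g) = \int_X(R + n(n-1))\,dV - 2(n-1)\Vol(g),
\]
whose first variation is $-(E - \frac12(\tr E)g,\delta g)$. Along the segment from $\gh$ to $g$, both $\|E\|$ and $\|\delta g\|$ tend to zero, so
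\[
-2(n-1)\Vol(g) = \mathcal S(g) = \mathcal S(\gh) + o(1).
\]
On the $i$th inserted piece, the volume form of $\gh$ is $r^{n-2}\,dr\,d\theta\,dV_{S^{n-2}}$ and
\[
R + n(n-1) = r^{2-n}\big(m_i\,r\chi(r/\rho)\big)''.
\]
Integrating, we obtain
\[
\mathcal S(\gh) = -2(n-1)\Vol(M) + \beta\,|S^{n-2}|\sum_{i=1}^k\left(2b_i^{n-1} - m_i\right).
\]
Since $m_i = b_i^{n-1} + b_i^{n-3}$, this gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
For $\rho$ large, let $g_j$ be the metric obtained from Proposition \ref{prop:gluing} when exactly $j$ of the $b_i$ are equal to $b_-$. By (b) and \eqref{eq:lambdasize}, $g_j$ is nondegenerate and has index $j$. The inequalities between the volumes follow from (c), because
\begin{multline*}
\left(b_-^{n-3} - b_-^{n-1}\right) - \left(b_+^{n-3} - b_+^{n-1}\right)\\
= 2(n-3)b_*^{n-3}\left(\frac{\sinh((n-1)s)}{n-1} - \frac{\sinh((n-3)s)}{n-3}\right) > 0. \qedhere
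\end{multline*}
\end{proof}

\section{Connecting the two Einstein metrics}\label{sec:connecting}
We now take $k=1$, and let $g_\pm$ be the Einstein metrics on $X$ associated to $b_\pm$. As we have just seen, they have the index and volume properties asserted in Theorem \ref{thm:main}. In this section, $c$ and $C$ denote positive constants depending only on $n$. We will first fix a small $\varepsilon = \varepsilon(n)$, then take $s$ small in terms of $\varepsilon$, and finally take $\rho$ large in terms of $s$.

Identify the two inserted pieces by a smooth change of the variable $r$ which is a translation by $b_+-b_-$ near the core and the identity for $r\geq2$, and which differs from the identity by $O(s)$. The glued metrics $\gh_\pm$ then differ by $O(sr^{1-n})$, together with their derivatives. Since $r^{1-n}$ is square-integrable, Proposition \ref{prop:gluing}(a) gives
\begin{equation}\label{eq:close}
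\|g_+-g_-\|_{H^{\ell+2}}\leq Cs.
\end{equation}

We use $g_-$ as the background metric, so that $\Phi = -L+N$. The lowest eigenvalue $\lambda$ of $L$ satisfies $cs\leq-\lambda\leq Cs$. Let $\xi$ be a corresponding unit eigentensor, and write
\[
h = \alpha(h)\xi + h^\perp, \quad (h^\perp,\xi) = 0.
\]
By Proposition \ref{prop:gluing}(b) and the curvature bound, $Q(h^\perp)\geq c\|h^\perp\|^2_{H^1}$.

\subsection{The small zeros of the gauged operator}
\begin{lemma}\label{lem:zeros}
There is $h_*\neq0$ with $\Phi(h_*) = 0$ and $\|h_*\|_{H^\ell}\leq Cs$ such that $g_-+h_*$ is isometric to $g_+$. The only zeros of $\Phi$ with $\|h\|_{H^\ell}\leq\varepsilon$ and $|\alpha(h)|\leq|\alpha(h_*)|$ are $0$ and $h_*$.
\end{lemma}

\begin{proof}
For a vector field $Z$ which is small in $H^{\ell+1}$, consider the tension field of the map $F = \exp Z:(X,g_+)\to(X,g_-)$, parallel translated back to the base point. By \eqref{eq:close}, it equals $\Delta Z-(n-1)Z$ plus a remainder whose norm in $H^{\ell-1}$ is $O(s+\|Z\|^2_{H^{\ell+1}})$ and whose Lipschitz constant is $O(s+\|Z\|_{H^{\ell+1}})$. The operator $\Delta-(n-1)$ is uniformly invertible, so there is a harmonic diffeomorphism $F$ with $\|Z\|_{H^{\ell+1}}\leq Cs$. Put $h_* = F_*g_+-g_-$. Then $E$ and $W$ both vanish at $g_-+h_*$, and $h_*\neq0$ because the volumes of $g_\pm$ differ.

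The restriction of $L$ to the orthogonal complement of $\xi$ is uniformly invertible. By the implicit function theorem, the zeros of $\Phi$ with $\|h\|_{H^\ell}\leq\varepsilon$ lie on a smooth curve $\alpha\mapsto\alpha\xi+v(\alpha)$ with $v(0) = v'(0) = 0$. They correspond to the zeros of
\[
f(\alpha) = \big(\Phi(\alpha\xi+v(\alpha)),\xi\big),
\]
which satisfies $f'(0) = -\lambda\geq cs$ and $|f'''|\leq C$. If $f$ had three zeros in the interval $|\alpha|\leq|\alpha(h_*)|$, then $f'$ and $f''$ would each vanish somewhere in this interval. Since $|\alpha(h_*)|\leq Cs$, we would have $|f'(0)|\leq Cs^2$, which is impossible for small $s$.
\end{proof}

\subsection{A cone estimate for ancient solutions}
The next lemma is an instance of the cone property from the theory of inertial manifolds (see \cite{MalletParetSell}).

\begin{lemma}\label{lem:cone}
Suppose that $h$ and $\tilde h$ are smooth solutions to \eqref{eq:gauged} on $(-\infty,T]$ whose $H^\ell$-norms are at most $\varepsilon$. Then
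\begin{equation}\label{eq:cone}
\|(h-\tilde h)^\perp\|\leq|\alpha(h)-\alpha(\tilde h)|
\end{equation}
for all $t\leq T$, and
\begin{equation}\label{eq:apriori}
\sup_{t\leq T}\|h\|_{H^\ell}\leq C\sup_{t\leq T}|\alpha(h)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $d = h-\tilde h$ and $Y = \|d^\perp\|^2-\alpha(d)^2$. One integration by parts shows that
\[
|(N(h)-N(\tilde h),z)|\leq C\varepsilon\|d\|_{H^1}\|z\|_{H^1}
\]
for any $z$. Taking $z = d^\perp-\alpha(d)\xi$, we obtain
\[
\tfrac12Y'\leq-(c-C\varepsilon)\|d^\perp\|_{H^1}^2 + (|\lambda|+C\varepsilon)\alpha(d)^2\leq-\tfrac c2Y,
\]
provided $\varepsilon$ and $s$ are small. Since $Y$ is bounded on $(-\infty,T]$, it follows that $Y\leq0$. This is \eqref{eq:cone}.

Differentiating \eqref{eq:gauged} up to $\ell$ times and integrating by parts, we also have
\[
\tfrac12\tfrac{d}{dt}\|h\|_{H^\ell}^2\leq-(1-C\varepsilon)\|h\|^2_{H^{\ell+1}} + C\|h\|^2_{H^\ell}\leq-\|h\|^2_{H^\ell} + C\|h\|^2,
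\]
where the last step is by interpolation. Hence $\sup\|h\|_{H^\ell}\leq C\sup\|h\|$. We obtain \eqref{eq:apriori} upon applying \eqref{eq:cone} with $\tilde h = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:cone}, applied to the stationary solutions $0$ and $h_*$, we have $\alpha(h_*)\neq0$. We may choose the sign of $\xi$ so that $\alpha(h_*)>0$.

The equilibrium $0$ is nondegenerate and has index one. The unstable manifold theorem for parabolic equations \cite[Chapter 9]{Lunardi} provides a smooth solution $h(t)$ to \eqref{eq:gauged}, defined for $t\ll0$, which has $\alpha(h(t))>0$ and tends to zero exponentially in $C^\infty$ as $t\to-\infty$. Extend this solution forward. Let $T\in(-\infty,\infty]$ be the supremum of the times up to which it exists and satisfies $\|h\|_{H^\ell}\leq\varepsilon$.

We claim that $\alpha(h(t))$ is strictly increasing and less than $\alpha(h_*)$ on $(-\infty,T)$. The difference $d$ of two smooth solutions to \eqref{eq:gauged} satisfies
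\[
|\partial_td-g^{ij}\nabla_i\nabla_jd|\leq C'(|d|+|\nabla d|)
\]
on each compact time interval, for some constant $C'$. By backward uniqueness \cite{AgmonNirenberg}, two solutions which agree at one time agree at all earlier times. Now suppose that $\alpha(h(t_1)) = \alpha(h(t_2))$ with $t_1<t_2<T$. Applying \eqref{eq:cone} to $h$ and a time translate of $h$, we obtain $h(t_1) = h(t_2)$. Then $h$ is periodic on $(-\infty,t_2]$, which is impossible for a nonzero solution that tends to zero. Likewise, if $\alpha(h(t_1)) = \alpha(h_*)$, then $h = h_*$ on $(-\infty,t_1]$, which is also impossible. The claim follows.

By \eqref{eq:apriori}, $\|h(t)\|_{H^\ell}\leq Cs\leq\varepsilon/2$ for all $t<T$. Since $H^\ell\subset C^{2,\delta}$ for some $\delta>0$, the solution can be continued as long as this bound holds, so $T = \infty$. The function $\alpha(h(t))$ increases to a limit in $(0,\alpha(h_*)]$, and \eqref{eq:cone} shows that $h(t)$ is Cauchy in $L^2$ as $t\to\infty$. By parabolic regularity, $h(t)$ converges smoothly to a zero of $\Phi$. According to Lemma \ref{lem:zeros}, this zero is $h_*$.

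Finally, we remove the gauge. The vector field $W$ decays exponentially as $t\to-\infty$, so we may normalize the flow $\Xi_t$ of $-W$ to converge to the identity as $t\to-\infty$. Then
\[
g(t) = \Xi_t^*(g_-+h(t))
\]
solves \eqref{eq:nrf} on $X\times(-\infty,\infty)$ and converges exponentially to $g_-$ as $t\to-\infty$.

For large $t_1$, the metric $g_-+h(t_1)$ is close to the Einstein metric $g_-+h_*$, at which $L$ is positive definite. Restart the gauged flow from $g_-+h(t_1)$, now using $g_-+h_*$ as the background. By the principle of linearized stability \cite[Chapter 9]{Lunardi}, the new perturbation and its vector field $W$ decay exponentially in $C^\infty$. The associated solution to \eqref{eq:nrf} thus converges exponentially to a pull-back of $g_+$. By uniqueness, this solution differs from $g(t)$ by a fixed diffeomorphism for $t\geq t_1$. Hence $g(t)$ converges smoothly and exponentially fast to a metric isometric to $g_+$, which we take to be the metric $g_+$ of the theorem.
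\end{proof}

\end{document}
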